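\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Optimal Khinchin--Kahane inequalities on Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constants in the reverse H\"older inequalities for the volume of a random $k$-dimensional projection of a compact convex set in $\R^n$, for all $k$ and $n$ and all exponents greater than $-1$. The extremal sets are exactly those of dimension $k$. The inequalities follow from a comparison in the convex order, which we prove by deforming the set with a Brownian motion on the linear group. We also treat central sections and mixed volumes, and obtain the sharp variance bound for the Gaussian estimator of the intrinsic volumes.
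\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Integral geometry, which goes back to the formulas of Cauchy and Kubota, measures a convex set by averaging the sizes of its shadows. Let $K\subset\R^n$ be compact and convex, let $E$ be a uniformly distributed element of the Grassmannian $G_{n,k}$, and write $|P_EK|$ for the $k$-dimensional volume of the orthogonal projection of $K$ onto $E$. The mean of $|P_EK|$ is, up to a constant, the intrinsic volume $V_k(K)$. For a textbook account and historical references, see \cite{schneider}. See \cite{tsirelson} for the equivalent Gaussian formulation, in which $P_E$ is replaced by a $k\times n$ matrix $\Gamma$ with independent standard normal entries.

A mean value describes a typical shadow only if the fluctuations are under control, and the usual way of controlling them is to compare moments. For $k=1$ the length of the shadow is a seminorm of the direction, and the comparison is the Khinchin--Kahane inequality. Its best constants follow from the S-inequality of Lata{\l}a and Oleszkiewicz \cite{LO}, and the worst set is a segment. The case $k=n-1$ is the same statement, because the volume of a projection onto a hyperplane is a seminorm of the normal vector.

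For $2\le k\le n-2$ the situation is different. The volume $|\Gamma K|$ is a seminorm of each row of $\Gamma$, but it is not a convex function of $\Gamma$. Applying the one-dimensional result to one row after another gives constants which are exponential in $k$. Paouris, Pivovarov and Valettas \cite{PPV} established reverse H\"older and deviation inequalities for $|P_EK|$, for positive and negative moments. These are formulated for the volume radius and involve unspecified absolute constants. For special bodies there are also limit theorems; see \cite{PPZ} for the cube. To our knowledge, the best constants and the extremal sets have remained unknown throughout the range $2\le k\le n-2$.

Given this lack of joint convexity, we look for a deformation of $K$ which respects the structure that is available. Invertible linear maps do so, and we let them act through a Brownian motion on $GL(n)$. This noise flattens the set: after a long time its random shadows are distributed, up to scale, like those of a $k$-dimensional set. It then suffices to show that the fluctuations increase on average along the process.

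Two facts combine to give this monotonicity. The first is algebraic. On the averages that concern us, the generator of the process agrees with the Casimir operator of $GL(n)$, and the Casimir operator acts through dilations alone. The second is geometric. Stretching one direction by a factor $s\ge1$ multiplies each quantile of $|\Gamma K|$ by a factor between $1$ and $s$. The logarithmic gradient of a quantile is therefore a symmetric matrix $m$ with $0\le m\le I$ and $\Tr m=k$. The drift that we need to control turns out to be a positive multiple of $\Tr(m-m^2)$.

Several of these ideas have precedents. Summing second variations over the noncompact directions of a group action goes back to Lawson and Simons \cite{LS73}, and the comparison of diffusions in the convex order to Hajek \cite{hajek}. Our result is a real counterpart of the Wehrl-type inequalities for coherent states. These were proved for $SU(2)$ by Lieb and Solovej \cite{LiebSolovej} and, for the entropy and the moments, for all compact connected semisimple groups by Zhang, as reported in \cite[Section 1]{reuvers}. In that setting, integrals over superlevel sets were used in \cite{NT}, and the collapse onto coherent states under isotropic noise was studied in \cite{JC}. Those results concern holomorphic objects. Here there is no complex structure, and convexity takes its place.

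\subsection*{Main contributions of this paper}
Section \ref{densities} introduces convex densities, a class which contains all projection functions, and proves their monotonicity under stretching. Section \ref{noise} introduces the stochastic deformation and computes its drift. Section \ref{collapse} treats the long time behaviour and proves the main comparison, Theorem \ref{main}. In Section \ref{projections} we deduce that
\begin{equation}\label{intro}
\big(\E|P_EK|^q\big)^{1/q}\le\frac{c_q}{c_p}\,\big(\E|P_EK|^p\big)^{1/p},\qquad -1<p<q<\infty,
\end{equation}
whenever $\dim K\ge k$, where
\begin{equation}\label{cp}
c_p^{\,p}=\prod_{i=1}^k
\frac{\Gamma\big(\frac{i+p}2\big)\,\Gamma\big(\frac{n-k+i}2\big)}
{\Gamma\big(\frac i2\big)\,\Gamma\big(\frac{n-k+i+p}2\big)}.
\end{equation}
Equality holds if and only if $\dim K=k$. For fixed $p$ and $q$ the constant is of order $(k(n-k)/n)^{(q-p)/4}$, so it is only polynomial in $k$. Finally, Section \ref{others} treats two further examples, central sections and mixed volumes.

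\section{Convex densities on Grassmannians}\label{densities}

Functions on the cone of simple $k$-vectors which are convex along every line in that cone were studied by Busemann, Ewald and Shephard \cite{BES}. This weak convexity is the only property of projection functions that we shall use. We describe it in \ref{def-section}, recall the Gaussian model in \ref{gauss-section}, and prove the monotonicity in \ref{mono-section}.

Throughout, $1\le k\le n-1$. We write $e_1,\dots,e_n$ for the standard basis and put $\omega_j=e_1\wedge\dots\wedge e_j$, with $\omega_0=1$. Matrices act on multivectors in the usual way. The symbol $\chi_j$ denotes the length of a standard Gaussian vector in $\R^j$, and the factors in a product of such variables are independent. For a positive random variable $V$ we set $\|V\|_p=(\E V^p)^{1/p}$ and $\|V\|_0=\exp\E\log V$.

\subsection{Convex densities and duality}\label{def-section}
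A \emph{convex $k$-density} on $\R^n$ is a function $\varphi$ from real $n\times k$ matrices to $[0,\infty)$ which is convex in the first column and satisfies
\begin{equation}\label{density}
\varphi(Yh)=|\det h|\,\varphi(Y)\qquad\text{for every $k\times k$ matrix $h$}.
\end{equation}
Such a function is a seminorm in each column. Expanding the columns $y_i$ in a basis gives $\varphi(Y)\le C\prod_i|y_i|$, so $\varphi$ is locally Lipschitz. By \eqref{density} it depends only on $y_1\wedge\dots\wedge y_k$. We therefore also regard $\varphi$ as a continuous, even, one-homogeneous function on the closed cone of simple $k$-vectors.

The class is preserved by sums, by averages, and by the substitution $\varphi\mapsto\varphi(g\,\cdot)$ for $g\in GL(n)$. It contains the Euclidean norm $|\xi|$ and the \emph{flat density}
\[
\varphi_0(\xi)=|\langle\xi,\omega_k\rangle|.
\]
It is also preserved by the Hodge star, as follows.

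\begin{lemma}\label{dual}
If $\varphi$ is a convex $k$-density, then $\varphi^*(\zeta):=\varphi(*\zeta)$ is a convex $(n-k)$-density.
\end{lemma}

\begin{proof}
Only convexity needs to be checked. Fix a nonzero simple $(n-k-1)$-vector $\vartheta$, and let $W$ be the orthogonal complement of its span, so that $\dim W=k+1$. The map $x\mapsto *(x\wedge\vartheta)$ is linear and takes values in $\Lambda^kW$. Every element of $\Lambda^kW$ is simple, and two hyperplanes of $W$ contain a common subspace of dimension $k-1$. Hence any two elements of $\Lambda^kW$ can be written as $y\wedge\eta$ and $y'\wedge\eta$ with the same simple $(k-1)$-vector $\eta$. It follows that $\varphi$ is a seminorm on $\Lambda^kW$.
\end{proof}

\subsection{The Gaussian model}\label{gauss-section}
From now on, $\xi$ is the exterior product of a uniformly distributed orthonormal $k$-frame, and $R$ is an independent variable with the law of $\chi_n$. Signs of $k$-vectors play no role, since densities are even.

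Let $Y$ be a standard Gaussian $n\times k$ matrix. By rotation invariance and Gram--Schmidt orthogonalisation,
\begin{equation}\label{polar}
y_1\wedge\dots\wedge y_k\overset{d}{=}\chi_{n-k+1}\cdots\chi_{n-1}\,R\,\xi ,
\end{equation}
with all factors independent. Moreover, $D:=\varphi_0(Y)$ is the absolute value of a $k\times k$ Gaussian determinant, so $D\overset{d}{=}\chi_1\cdots\chi_k$. Since $\E\chi_j^p=2^{p/2}\Gamma(\frac{j+p}2)/\Gamma(\frac j2)$, we obtain
\begin{equation}\label{flat-moments}
\|\varphi_0(\xi)\|_p=c_p\in(0,\infty)\qquad\text{for } p>-1,
\end{equation}
where $c_p$ is given by \eqref{cp}, and by continuity at $p=0$.

We shall need a description of $R\xi$ which singles out one direction.

\begin{lemma}\label{representation}
Let $e$ be a unit vector. Up to sign, $R\xi$ has the law of $(z+re)\wedge\eta$, where $\eta$ is a random unit simple $(k-1)$-vector spanning a subspace $H\subset e^\perp$, the number $r\ge0$ is random, and, conditionally on $(\eta,r)$, the vector $z$ is standard Gaussian in $e^\perp\cap H^\perp$.
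\end{lemma}

\begin{proof}
The vector $b=Y^Te\in\R^k$ is standard Gaussian and independent of the projection of $Y$ onto $e^\perp$. Multiply $Y$ on the right by an orthogonal matrix, depending only on $b$, which turns $b^T$ into $(r,0,\dots,0)$ with $r=|b|$. This gives
\[
y_1\wedge\dots\wedge y_k=\pm(z_1+re)\wedge z_2\wedge\dots\wedge z_k ,
\]
where the $z_i$ are independent standard Gaussian vectors in $e^\perp$, independent of $b$. Let $\eta$ be the normalisation of $z_2\wedge\dots\wedge z_k$, and let $z$ be the projection of $z_1$ onto $e^\perp\cap H^\perp$. The $k$-vector $(z+re)\wedge\eta$ spans the column space of $Y$, which is uniformly distributed. Its length is $(|z|^2+|b|^2)^{1/2}$. Conditionally on $\eta$, the pair $(z,b)$ is standard Gaussian in a space of dimension $(n-k)+k=n$. Its length therefore has the law of $\chi_n$ and is independent of $\eta$ and of the direction of $(z,b)$. These last two objects determine the direction of $(z+re)\wedge\eta$.
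\end{proof}

\subsection{Monotonicity under stretching}\label{mono-section}
For a unit vector $e$, the map $d_t=\exp(t\,ee^T)$ stretches the direction $e$ by the factor $\exp(t)$ and fixes $e^\perp$.

\begin{proposition}\label{mono}
Let $\varphi$ be a convex $k$-density. As $t$ increases,
\begin{enumerate}
\item the variable $R\,\varphi(d_t\xi)$ is stochastically nondecreasing;
\item the variable $\exp(-t)\,R\,\varphi(d_t\xi)$ is stochastically nonincreasing.
\end{enumerate}
\end{proposition}

\begin{proof}
$(1)$ By Lemma \ref{representation}, the variable has the law of $N(z+\exp(t)\,re)$, where $N(x)=\varphi(x\wedge\eta)$ is a seminorm. Condition on $(\eta,r)$, fix $\tau>0$, and consider
\[
s\longmapsto\Pb\big(N(z+se)\le\tau\big),\qquad s\in\R .
\]
This function is even, because $N$ is even and $z$ is symmetric. It is a marginal of a log-concave function of $(z,s)$, so it is log-concave by Pr\'ekopa's theorem \cite{prekopa}. Hence it is nonincreasing for $s\ge0$, as in Anderson's inequality \cite{anderson}. Now put $s=\exp(t)\,r$ and average over $(\eta,r)$.

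$(2)$ Write $\xi=*\zeta$, where $\zeta$ is a uniformly distributed unit simple $(n-k)$-vector. In an orthonormal basis containing $e$, one checks on the coordinate multivectors that $\exp(-t)\,d_t(*\zeta)=*(d_{-t}\zeta)$. The variable is thus $R\,\varphi^*(d_{-t}\zeta)$. The claim follows from Lemma \ref{dual} and part (1), applied with $n-k$ in place of $k$.
\end{proof}

\begin{remark}[On the radial factor]
The same radius $\chi_n$ serves in Lemma \ref{representation} for $k$ and for $n-k$. This is why we work with $R\xi$ and restore the other factors of \eqref{polar} only at the end.
\end{remark}

\paragraph{\bf Summary.}
Convex densities form a class which is stable under linear maps and under duality. Convexity shows that a stretch cannot decrease the quantiles of $R\varphi(\xi)$, and duality shows that it cannot increase them by more than the stretching factor. Convexity will enter the sequel only through these two bounds.

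\section{Convexity preserving stochastic deformations}\label{noise}

We now let the density evolve under random linear maps. The process is the Brownian motion of ellipsoids introduced by Dynkin, for which we refer to \cite{NRW}. In this section $\varphi$ is a \emph{regular} convex density, by which we mean that it is smooth and strictly positive on matrices of rank $k$. This restriction will be removed in Section \ref{collapse}.

\subsection{Brownian motion on the linear group}
Let $(S_a)$ be an orthonormal basis of the symmetric $n\times n$ matrices for the pairing $\langle S,S'\rangle=\Tr(S^TS')$. For a smooth function $F$ on $GL(n)$, put
\[
\partial_SF(g)=\frac{d}{dt}\Big|_{t=0}F\big(g\exp(tS)\big),\qquad
\Delta F=\sum_a\partial_{S_a}^2F,\qquad
\nabla F=\sum_a(\partial_{S_a}F)\,S_a .
\]
The last two expressions do not depend on the choice of basis. With independent Wiener processes $W^a_t$, the Stratonovich equation
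\begin{equation}\label{SDE}
dg_t=\sum_a g_tS_a\circ dW^a_t,\qquad g_0=I,
\end{equation}
defines a diffusion on $GL(n)$ with generator $\frac12\Delta$. Both $g_t$ and $g_t^{-1}$ solve linear equations with constant coefficients. Consequently,
\begin{equation}\label{moments-g}
\sup_{s\le t}\big(\|g_s\|+\|g_s^{-1}\|\big)\quad\text{has finite moments of all orders.}
\end{equation}
Each $\varphi(g_t\,\cdot)$ is again a regular convex density.

\begin{remark}[On the geometry of the noise]
If a subspace is identified with its orthogonal projection $P$, then $G_{n,k}$ becomes an isospectral orbit. The group $\exp(tS)$ acts on it through the double bracket vector field $[P,[P,S]]$ of \cite{brockett}. Thus $g_t^T$ is the stochastic flow on this orbit generated by all such fields with independent white noise coefficients.
\end{remark}

\subsection{The Casimir identity}
The next lemma computes the generator on averages over the Grassmannian. It rests on the classical relation between the Casimir operators of $GL(n)$ and $GL(k)$ acting on $n\times k$ matrices \cite{howe}, which we verify directly.

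\begin{lemma}\label{casimir}
Let $f$ be smooth on $\R$ and put $X_g=\log\varphi(g\xi)$. Then
\[
\Delta\,\E f(X_g)=\E\big[k\,f''(X_g)+k(n-k)\,f'(X_g)\big].
\]
\end{lemma}

\begin{proof}
Fix $g$ and put $X(Y)=\log\varphi(gY)$ for matrices $Y=(y_{i\alpha})$ of rank $k$. For an $n\times n$ matrix $B$, let $L_B$ denote differentiation along the flow $Y\mapsto\exp(tB)Y$. If $Q$ is a uniform orthonormal $k$-frame, then
\[
\partial_B^2\,\E f(X_g)=\E\big[(L_B^2f(X))(Q)\big].
\]
This vanishes when $B$ is skew, because the law of $Q$ is rotation invariant. Let $(A_b)$ be an orthonormal basis of the skew matrices. We may then compute $\Delta$ with the operator
\[
\mathcal C=\sum_aL_{S_a}^2-\sum_bL_{A_b}^2=\sum_{i,j}L_{ij}L_{ji},
\qquad L_{ij}=\sum_\alpha y_{j\alpha}\,\partial_{i\alpha},
\]
where $\partial_{i\alpha}=\partial/\partial y_{i\alpha}$. The generators of the right action of $GL(k)$ are $N_{\alpha\beta}=\sum_iy_{i\alpha}\,\partial_{i\beta}$. With $\mathcal N=\sum_\alpha N_{\alpha\alpha}$ and $\mathcal Q=\sum y_{j\alpha}y_{i\beta}\,\partial_{i\alpha}\partial_{j\beta}$, the product rule gives
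\[
\mathcal C=\mathcal Q+n\,\mathcal N,\qquad
\sum_{\alpha,\beta}N_{\alpha\beta}N_{\beta\alpha}=\mathcal Q+k\,\mathcal N .
\]
Hence $\mathcal C=\sum N_{\alpha\beta}N_{\beta\alpha}+(n-k)\mathcal N$. By \eqref{density} we have $N_{\alpha\beta}X=\delta_{\alpha\beta}$. It follows that $\mathcal Cf(X)=kf''(X)+k(n-k)f'(X)$.
\end{proof}

\subsection{The drift of the Lorenz curve}\label{lorenz-section}
For an integrable random variable $Z\ge0$ and $a\in(0,1)$, put
\begin{equation}\label{lorenz}
\mathcal L_a(Z)=\inf_{\tau>0}\big\{\E(Z-\tau)_++a\tau\big\}.
\end{equation}
This is the variational formula of \cite{RU} for the integral of $Z$ over its upper tail of probability $a$. It is clear from \eqref{lorenz} that $\mathcal L_a$ is positively homogeneous, that it is $1$-Lipschitz in $L^1$, and that $0\le\mathcal L_a(Z)\le\E Z$.

Fix $a\in(0,1)$ and $p\in(-1,\infty)\setminus\{0\}$, and define
\[
V_g=R\,\varphi(g\xi),\qquad M(g)=\E V_g^p,\qquad U(g)=\mathcal L_a(V_g^p),
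\]
together with the constant $\lambda=kp^2+k(n-k)p$.

\begin{proposition}\label{drift}
The functions $M$ and $U$ are smooth, and
\[
\Delta M=\lambda M,\qquad \Delta U\ge\lambda U .
\]
\end{proposition}

\begin{proof}
The statement for $M$ is Lemma \ref{casimir} with $f(x)=\exp(px)$.

Put $T(g,\tau)=\E(V_g^p-\tau)_+$ for $\tau>0$, and denote derivatives in $\tau$ by subscripts. The function $h(\tau)=\E(R^p-\tau)_+$ is smooth, and $h''$ is the density of $R^p$, which is positive. We have $T=\E f(X_g,\tau)$, where
\[
f(x,\tau)=\exp(px)\,h\big(\tau\exp(-px)\big).
\]
Since the Grassmannian is compact, $T$ is smooth and $T_{\tau\tau}>0$. The function $f$ satisfies
\[
\partial_xf=p(f-\tau f_\tau),\qquad \partial_x^2f=p^2(f-\tau f_\tau+\tau^2f_{\tau\tau}),
\]
so Lemma \ref{casimir} gives
\begin{equation}\label{wave}
\Delta T=\lambda(T-\tau T_\tau)+kp^2\tau^2T_{\tau\tau}.
\end{equation}

The derivative $T_\tau=-\Pb(V_g^p>\tau)$ increases strictly from $-1$ to $0$. The infimum in \eqref{lorenz} is therefore attained at the unique $\tau=\tau(g)$ with $T_\tau=-a$. This point depends smoothly on $g$, and there $U=T-\tau T_\tau$. Differentiating twice along $g\exp(tS)$ yields
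\[
\partial_S^2U=\partial_S^2T-\frac{(\partial_ST_\tau)^2}{T_{\tau\tau}} .
\]
Define the symmetric matrix
\[
m=\frac{\nabla(-pT_\tau)}{p^2\tau\,T_{\tau\tau}},
\]
where the gradient is taken at fixed $\tau$. Summing over $S=S_a$ and using \eqref{wave}, we obtain
\begin{equation}\label{key}
\Delta U=\lambda U+p^2\tau^2\,T_{\tau\tau}\,\big(k-\Tr m^2\big).
\end{equation}

It remains to show that $\Tr m^2\le k$. Replacing $g$ by $\exp(t)g$ multiplies $V_g$ by $\exp(kt)$. Hence $\partial_IT_\tau=-pk\tau T_{\tau\tau}$, which says that $\Tr m=k$. Next, whatever the sign of $p$, the quantity $-pT_\tau=p\,\Pb(V_g^p>\tau)$ is the expectation of a nondecreasing function of $V_g$. Apply Proposition \ref{mono} to the density $\varphi(g\,\cdot)$. Its two parts give, for every unit vector $e$,
\[
\langle m,ee^T\rangle\ge0
\qquad\text{and}\qquad
\langle m,ee^T-k^{-1}I\rangle\le0 .
\]
Thus $0\le m\le I$, and $\Tr m^2\le\Tr m=k$.
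\end{proof}

\paragraph{\bf Summary.}
Along the process \eqref{SDE}, the $p$-th moment grows at a rate which is the same for every density. The part of that moment carried by an upper tail of $V_g^p$ of fixed probability grows at least as fast. By \eqref{key}, the excess vanishes exactly when $m$ is a projection of rank $k$.

\section{Collapse onto flat densities}\label{collapse}

We now turn to the long time behaviour. The Lyapunov exponents of \eqref{SDE} are known to be distinct \cite{NRW}. We need a weighted form of this fact, which we prove below.

Let $s_1\ge\dots\ge s_n$ be the singular values of $g$, and put
\[
A(g)=s_1\cdots s_k,\qquad \delta(g)=s_{k+1}/s_k .
\]
We keep the notation of Section \ref{lorenz-section}, and we set
\[
V_0=R\,\varphi_0(\xi),\qquad \alpha=\mathcal L_a(V_0^p)/\E V_0^p .
\]
Constants denoted by $C$ may depend on $n$, $k$, $p$ and $\varphi$, but never on $g$ or $t$.

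\subsection{Degenerate positions}

\begin{lemma}\label{degenerate}
Let $\varphi$ be regular. Then $M(g)\le C A(g)^p$ for all $g$, and $U(g)/M(g)\to\alpha$ as $\delta(g)\to0$.
\end{lemma}

\begin{proof}
The law of $\xi$ is rotation invariant, so we may assume that $g=O\operatorname{diag}(s_1,\dots,s_n)$ with $O$ orthogonal. The diagonal matrix multiplies $\omega_k$ by $A$, and every other coordinate $k$-vector by at most $\delta A$. Therefore
\[
|\langle\xi,\omega_k\rangle|\le\frac{|g\xi|}{A}\le1,
\qquad
\Big|\frac{g\xi}{A}-\langle\xi,\omega_k\rangle\,O\omega_k\Big|\le\delta .
\]
A regular density is comparable to the Euclidean norm, so
\[
(V_g/A)^p\le C\,(V_0^p+R^p).
\]
The right side is integrable by \eqref{flat-moments}, and this gives the bound on $M$.

Take a sequence of matrices with $\delta\to0$, and pass to a subsequence along which $O$ converges to some $O_\infty$. By continuity of $\varphi$, we have $V_g/A\to\varphi(O_\infty\omega_k)\,V_0$ almost surely. By dominated convergence the $p$-th powers converge in $L^1$. Since $\varphi(O_\infty\omega_k)>0$, it follows that $U/M\to\alpha$ along this subsequence. Every sequence has such a subsequence, which proves the lemma.
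\end{proof}

\subsection{Estimation of the singular value gap}

\begin{lemma}\label{gap}
Put $\theta=(1+p)/2>0$. Then, for all $t\ge0$,
\[
\exp(-\lambda t/2)\;\E\big[A(g_t)^p\,\delta(g_t)^\theta\big]\le C\exp(-\theta^2t).
\]
\end{lemma}

\begin{proof}
For $0\le j\le n$, let $\ell_j(g)=\log|g^T\omega_j|$. Let $Q_j$ be an orthonormal frame of the span of $g^Te_1,\dots,g^Te_j$, and put $P_j=Q_jQ_j^T$. For symmetric $S$,
\[
\ell_j\big(g\exp(tS)\big)=\ell_j(g)+\tfrac12\log\det\big(Q_j^T\exp(2tS)\,Q_j\big).
\]
The first derivative at $t=0$ is $\Tr(P_jS)$. The second is $2\Tr\big(P_jS(I-P_j)S\big)$. Summing over a basis $(S_a)$ adapted to $P_j$ gives
\[
\nabla\ell_j=P_j,\qquad \Delta\ell_j=j(n-j).
\]
Now define
\[
\psi=\exp\big(p\,\ell_k+\theta(\ell_{k-1}-2\ell_k+\ell_{k+1})\big).
\]
We have $\Delta\log\psi=pk(n-k)-2\theta$. The projections $P_j$ are nested, so $\nabla\log\psi$ has the eigenvalue $p$ repeated $k-1$ times, then $p-\theta$ and $\theta$, and zero otherwise. Hence
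\[
\frac{\Delta\psi}{\psi}=pk(n-k)-2\theta+kp^2-2p\theta+2\theta^2=\lambda-2\theta^2 .
\]
For every orthogonal $O$, the process $\exp\big((\theta^2-\lambda/2)t\big)\,\psi(Og_t)$ is thus a positive local martingale starting from $1$. Consequently,
\begin{equation}\label{psi}
\E\,\psi(Og_t)\le\exp\big((\lambda/2-\theta^2)t\big).
\end{equation}

Let $\nu_j$ be the exterior product of the first $j$ left singular vectors of $g$. Then
\[
|\langle O^T\omega_j,\nu_j\rangle|\le\frac{\exp\ell_j(Og)}{s_1\cdots s_j}\le1 .
\]
Consider the set of $O$ for which the left side is at least $\frac12$ for $j=k-1,k,k+1$. Its Haar measure is positive and does not depend on $g$. On this set, $\psi(Og)\ge C^{-1}A(g)^p\delta(g)^\theta$. Therefore
\[
A(g)^p\,\delta(g)^\theta\le C\int_{O(n)}\psi(Og)\,dO ,
\]
and the lemma follows by integrating \eqref{psi} over $O$.
\end{proof}

\subsection{The comparison theorem}
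We can now compare an arbitrary convex density with the flat one.

\begin{theorem}\label{main}
Let $\varphi$ be a convex $k$-density on $\R^n$ which is not identically zero. Put $V=R\,\varphi(\xi)$ and $V_0=R\,\varphi_0(\xi)$. For every $p\in(-1,\infty)\setminus\{0\}$ we have $0<\E V^p<\infty$, and
\begin{equation}\label{cx}
\E\,\Phi\Big(\frac{V^p}{\E V^p}\Big)\le\E\,\Phi\Big(\frac{V_0^p}{\E V_0^p}\Big)
\end{equation}
for every convex $\Phi:(0,\infty)\to\R$. Moreover, for every convex $\Phi:\R\to\R$,
\begin{equation}\label{cxlog}
\E\,\Phi(\log V-\E\log V)\le\E\,\Phi(\log V_0-\E\log V_0).
\end{equation}
The same statements hold with $V$ and $V_0$ replaced by $\varphi(Y)$ and $D$, where $Y$ is a standard Gaussian $n\times k$ matrix.
\end{theorem}

\begin{proof}
Write $Z=V^p/\E V^p$ and $Z_0=V_0^p/\E V_0^p$. Up to an affine term, a convex function on $(0,\infty)$ is a mixture of the functions $(x-\tau)_+$ with $\tau\ge1$ and $(\tau-x)_+$ with $\tau<1$. Since $Z$ and $Z_0$ have the same mean, \eqref{cx} reduces to
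\begin{equation}\label{stoploss}
\E(Z-\tau)_+\le\E(Z_0-\tau)_+\qquad\text{for all }\tau>0 .
\end{equation}
This inequality is preserved under convergence of $V^p$ in $L^1$ to a nonzero limit.

\emph{Regular densities.} Fix $a\in(0,1)$ and $\varepsilon>0$, and put
\[
u=U-(\alpha+\varepsilon)M .
\]
By Proposition \ref{drift} we have $\Delta u\ge\lambda u$. It\^o's formula shows that $\exp(-\lambda t/2)\,u(g_t)$ is a local submartingale. It is a true submartingale, because $|u|$ is bounded by a multiple of $A^p$ and \eqref{moments-g} applies.

By Lemma \ref{degenerate}, there is $\delta_0>0$ such that $u(g)\le0$ whenever $\delta(g)<\delta_0$. For all other $g$ we have $u\le M\le CA^p$. Hence $u\le C\delta_0^{-\theta}A^p\delta^\theta$ everywhere, and Lemma \ref{gap} gives
\[
u(I)\le\exp(-\lambda t/2)\,\E\,u(g_t)\le C\delta_0^{-\theta}\exp(-\theta^2t).
\]
Letting $t\to\infty$ and then $\varepsilon\to0$, we find that $\mathcal L_a(Z)\le\mathcal L_a(Z_0)$ for every $a\in(0,1)$. Given $\tau>0$, choose $a=\Pb(Z>\tau)$, so that the infimum defining $\mathcal L_a(Z)$ is attained at $\tau$. Then
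\[
\E(Z-\tau)_+=\mathcal L_a(Z)-a\tau\le\mathcal L_a(Z_0)-a\tau\le\E(Z_0-\tau)_+ ,
\]
which is \eqref{stoploss}.

\emph{Positive densities.} Suppose that $\varphi$ is positive on unit simple $k$-vectors. Average $\varphi(O\,\cdot)$ against a smooth approximate identity on $O(n)$. This produces regular convex densities whose ratios to $\varphi$ tend uniformly to $1$. Thus \eqref{stoploss} holds for $\varphi$.

\emph{General densities.} The densities $\varphi+j^{-1}|\cdot|$ are positive, and the corresponding variables $V^{(j)}=V+R/j$ decrease to $V$. Note that $\E V>0$, since $\varphi$ is continuous and not identically zero. For $-1<p<0$, apply \eqref{cx} to $V^{(j)}$ with exponent $1$ and $\Phi(x)=x^p$. This gives
\[
\E (V^{(j)})^p\le C\,(\E V^{(j)})^p\le C\,(\E V)^p .
\]
By monotone convergence $\E V^p<\infty$, so $V>0$ almost surely and $(V^{(j)})^p\to V^p$ in $L^1$. For $p>0$ the same convergence holds by domination. Hence \eqref{stoploss} holds in general.

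\emph{The remaining statements.} Since $\E V^{1/2}$ and $\E V^{-1/2}$ are finite, $(Z-1)/p$ converges in $L^1$ to $\log V-\E\log V$ as $p\downarrow0$, and likewise for $V_0$. Applying \eqref{cx} to the functions $((x-1)/p-c)_+$ gives \eqref{cxlog} for $\Phi(x)=(x-c)_+$ and every real $c$. Both variables in \eqref{cxlog} are centred, so it follows for every convex $\Phi$.

Finally, by \eqref{polar}, the variables $\varphi(Y)$ and $D$ are obtained in law by multiplying $V$ and $V_0$ by the same independent factor. Conditioning on this factor proves the last assertion.
\end{proof}

The radial factor cancels in ratios of moments. We therefore obtain a statement on the Grassmannian itself.

\begin{corollary}\label{moments}
For every nonzero convex $k$-density $\varphi$, the function
\[
p\longmapsto\|\varphi(\xi)\|_p/c_p
\]
is nonincreasing on $(-1,\infty)$.
\end{corollary}

\begin{proof}
By independence and \eqref{flat-moments}, the function equals $\|V\|_p/\|V_0\|_p$. For $0<p<q$, use \eqref{cx} with $\Phi(x)=x^{q/p}$. For $-1<p<q<0$, use $\Phi(x)=-x^{q/p}$, and note that raising to the power $1/q$ reverses inequalities. Continuity at $p=0$ joins the two ranges.
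\end{proof}

\paragraph{\bf Summary.}
Under the weight of the $p$-th moment, the noise separates the $k$-th singular value from the next one at an exponential rate, for every $p>-1$. Every regular density then becomes flat in distribution. Together with the drift inequality, this shows that the flat density is the largest in the convex order.

\section{Projection example: the volume of a random shadow}\label{projections}

This section returns to the problem of the Introduction. Let $K\subset\R^n$ be compact and convex, with $\dim K\ge k$. No symmetry is assumed.

\subsection{The optimal constants}
Define
\[
\varphi_K(Y)=|Y^TK|=\big|\{(\langle y_1,x\rangle,\dots,\langle y_k,x\rangle):x\in K\}\big| .
\]
This function satisfies \eqref{density}, and it is not identically zero. If the columns of $Y$ form an orthonormal basis of $E$, it equals $|P_EK|$.

To check convexity, fix $y_2,\dots,y_k$. For $w=(w_2,\dots,w_k)$, let $K_w$ be the set of $x\in K$ with $\langle y_i,x\rangle=w_i$ for all $i\ge2$. By Fubini's theorem,
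\[
\varphi_K(Y)=\int_{\{w\,:\,K_w\ne\emptyset\}}
\Big(\max_{x\in K_w}\langle y_1,x\rangle-\min_{x\in K_w}\langle y_1,x\rangle\Big)\,dw ,
\]
which is convex in $y_1$. Thus $\varphi_K$ is a convex $k$-density.

\begin{theorem}\label{shadow}
Let $E$ be uniform in $G_{n,k}$, let $\Gamma$ be a standard Gaussian $k\times n$ matrix, and let $-1<p<q<\infty$. Then
\[
\frac{\big\|\,|P_EK|\,\big\|_q}{\big\|\,|P_EK|\,\big\|_p}\le\frac{c_q}{c_p},
\qquad\qquad
\frac{\big\|\,|\Gamma K|\,\big\|_q}{\big\|\,|\Gamma K|\,\big\|_p}
\le\prod_{i=1}^k\frac{\|\chi_i\|_q}{\|\chi_i\|_p}.
\]
In either inequality, equality holds if and only if $\dim K=k$. Moreover, \eqref{cx} and \eqref{cxlog} hold with $V$ and $V_0$ replaced by $|\Gamma K|$ and $\chi_1\cdots\chi_k$.
\end{theorem}

\begin{proof}
By \eqref{polar}, the two inequalities are equivalent and have the same equality cases. They follow from Corollary \ref{moments}, and the last assertion follows from Theorem \ref{main}. If $\dim K=k$, then $\varphi_K$ is a positive multiple of a rotation of $\varphi_0$, so equality holds.

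Conversely, suppose that equality holds for some $p<q$. The function $r\mapsto\|\,|\Gamma K|\,\|_r/\|D\|_r$ is nonincreasing and real analytic on $(-1,\infty)$. It is constant on $[p,q]$, and hence everywhere. Since $\E D^{-1}=\infty$, it follows that $\|\,|\Gamma K|\,\|_r\to0$ as $r\downarrow-1$.

If $d=\dim K>k$, then $K$ contains a $d$-dimensional ball. So $|\Gamma K|$ is bounded below by a positive multiple of a variable with the law of $\chi_{d-k+1}\cdots\chi_d$. All these indices are at least $2$, so $\E|\Gamma K|^{-1}<\infty$. This is a contradiction.
\end{proof}

\begin{remark}[On the size of the constants]
By Stirling's formula, $\log(\|\chi_i\|_q/\|\chi_i\|_p)=(q-p)/(4i)+O(i^{-2})$. Hence, up to factors depending only on $p$ and $q$, the Gaussian constant is $k^{(q-p)/4}$, and $c_q/c_p$ is $(k(n-k)/n)^{(q-p)/4}$.
\end{remark}

\subsection{Deviation inequalities}
The moment inequalities control both tails of the volume, uniformly in $K$. Let $\psi_1=(\log\Gamma)''$ be the trigamma function, and put
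\[
\sigma^2=\frac14\sum_{i=1}^k\Big[\psi_1\Big(\frac i2\Big)-\psi_1\Big(\frac{n-k+i}2\Big)\Big]
=\frac12\log\frac{k(n-k)}n+O(1).
\]

\begin{corollary}
Let $X=\log|P_EK|$. For $t>0$, $\varepsilon>0$ and $0<s<1$,
\[
\Pb(X\ge\E X+t)\le\exp\Big(-\frac{t^2}{2\sigma^2}\Big),
\qquad
\Pb\big(|P_EK|\le\varepsilon\,\E|P_EK|\big)\le\Big(\frac{\varepsilon\,c_1}{c_{-s}}\Big)^s .
\]
\end{corollary}

\begin{proof}
Theorem \ref{shadow} with $p=0$ gives $\log\E\exp(q(X-\E X))\le\Lambda(q)$ for $q>0$, where $\Lambda(q)=q\log(c_q/c_0)$. We have $\Lambda(0)=\Lambda'(0)=0$, and by \eqref{cp},
\[
\Lambda''(q)=\frac14\sum_{i=1}^k\Big[\psi_1\Big(\frac{i+q}2\Big)-\psi_1\Big(\frac{n-k+i+q}2\Big)\Big].
\]
Since $\psi_1$ is convex, this is at most $\sigma^2$ for $q\ge0$. The first bound now follows from Markov's inequality with $q=t/\sigma^2$. The second is Markov's inequality for $|P_EK|^{-s}$, combined with Theorem \ref{shadow} for the exponents $-s$ and $1$.
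\end{proof}

\subsection{Estimation of intrinsic volumes}
In its Gaussian form, Kubota's formula reads $V_k(K)=\E|\Gamma K|/\E D$, where $V_k$ is normalised to agree with volume on $k$-dimensional sets \cite{schneider,tsirelson}. With independent copies $\Gamma_1,\dots,\Gamma_N$ of $\Gamma$, the average
\[
\widehat V=\frac1{N\,\E D}\sum_{j=1}^N|\Gamma_jK|
\]
is therefore an unbiased estimator of $V_k(K)$. Theorem \ref{shadow} determines its worst case variance.

\begin{corollary}
We have
\[
\operatorname{Var}\widehat V\le\frac{\beta_k-1}{N}\,V_k(K)^2,
\qquad
\beta_k=\frac{\sqrt\pi\;\Gamma(\frac k2+1)}{\Gamma(\frac{k+1}2)}\le\sqrt{\frac{\pi(k+1)}2},
\]
and the variance bound is attained if and only if $\dim K=k$. In particular, if $N\ge4\beta_k\varepsilon^{-2}$, then $\widehat V$ has relative error at most $\varepsilon$ with probability at least $3/4$.
\end{corollary}

\begin{proof}
Take $p=1$ and $q=2$ in Theorem \ref{shadow}. We have $\E D^2=k!$. The identity $\E\chi_i\,\E\chi_{i+1}=i$ gives $(\E D)^2=k!\,\E\chi_1/\E\chi_{k+1}$. Hence $\E D^2/(\E D)^2=\E\chi_{k+1}/\E\chi_1=\beta_k$. The upper bound on $\beta_k$ follows from $\E\chi_{k+1}\le\sqrt{k+1}$, and the last assertion is Chebyshev's inequality.
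\end{proof}

\begin{remark}[On computation]
The corollary reduces the approximation of $V_k(K)$, for any $k$ and $n$, to the approximation of $O(\sqrt k\,\varepsilon^{-2})$ volumes of convex bodies in $\R^k$. Such volumes can be approximated in randomised polynomial time in the usual oracle model \cite{DFK}. For comparison, the algorithm for mixed volumes in \cite{DGH} covers $V_k$ when $k$ or $n-k$ is $o(\log n/\log\log n)$.
\end{remark}

\section{Two further examples}\label{others}

Theorem \ref{main} applies to every convex density. This section records two more families, for which the required convexity is classical.

\subsection{Central sections and marginals}
Let $f$ be an even log-concave function on $\R^n$ with $0<\int f<\infty$, and put $w(E)=\int_Ef$ for $E\in G_{n,k}$. If $f$ is the indicator function of a symmetric convex body $K$, then $w(E)=|K\cap E|$. If $f$ is a probability density, then $w(E)$ is the value at the origin of its marginal on $E^\perp$.

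\begin{proposition}
For $-\infty<r<s<1$ and uniform $E$,
\[
\|w(E)\|_s\le\frac{c_{-r}}{c_{-s}}\,\|w(E)\|_r .
\]
The constant is optimal, even among indicator functions of symmetric convex bodies.
\end{proposition}

\begin{proof}
Put $\varphi(Y)=\big(\int_{\R^k}f(Yx)\,dx\big)^{-1}$, with $1/\infty=0$. This function satisfies \eqref{density} and equals $1/w$ on orthonormal frames. Fix $y_2,\dots,y_k$. If they are linearly dependent, then $\varphi$ vanishes for every $y_1$. Otherwise, let $H$ be their span and let $F$ be the integral of $f$ along the translates of $H$. By \cite{prekopa}, $F$ is an even log-concave function on $\R^n/H$ with finite positive integral. For every such function, $y\mapsto(\int_\R F(ty)\,dt)^{-1}$ is a norm. This is Ball's extension \cite{ball} of Busemann's theorem \cite{busemann}. As a function of $y_1$, our $\varphi$ is a constant multiple of this norm, so $\varphi$ is a convex density. The inequality is Corollary \ref{moments} for the exponents $-s<-r$.

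For optimality, take the product of the unit ball of $\R^k$ with the ball of radius $L$ in $\R^{n-k}$. As $L\to\infty$, the function $1/w$ decreases to a positive multiple of $\varphi_0$. All the moments involved converge, by monotone convergence.
\end{proof}

\subsection{Mixed volumes}
Let $K_1,\dots,K_k\subset\R^n$ be compact and convex, and let $v(E)$ be the mixed volume of $P_EK_1,\dots,P_EK_k$, computed in $E$.

\begin{proposition}
If $v$ is not identically zero, then $\|v(E)\|_q\le(c_q/c_p)\,\|v(E)\|_p$ for $-1<p<q<\infty$, and the constant is optimal.
\end{proposition}

\begin{proof}
The mixed volume of $Y^TK_1,\dots,Y^TK_k$ in $\R^k$ satisfies \eqref{density}. When $y_1$ moves along a line, each point of each set $Y^TK_i$ moves with constant speed parallel to the first coordinate axis. These sets therefore form shadow systems in a common direction. Mixed volumes are convex along such systems, by Shephard's theorem \cite{shephard}. Corollary \ref{moments} thus applies. Equality holds when all the $K_i$ are the same $k$-dimensional set.
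\end{proof}

\section{Conclusion and open problems}

We first recall the course of the argument. Convexity in one vector at a time, together with Hodge duality, gave two-sided bounds on the response of the quantiles to a stretch. The Casimir identity turned these bounds into a submartingale for Brownian motion on the linear group. Since this process flattens every regular density, the flat density is extremal in the convex order. This gave the best constants in \eqref{intro} and their equality cases, together with the corresponding inequalities for sections and mixed volumes.

Several questions are not answered by this work.
\begin{itemize}
\item The moment inequalities hold on the Grassmannian itself, but the comparison for arbitrary convex functions was proved only after multiplication by the independent radius $\chi_n$. We do not know whether this factor can be removed.
\item For $k=1$, the S-inequality of \cite{LO} compares ratios of individual quantiles, which is stronger than Theorem \ref{main}. We have not proved such a dilation inequality for $|\Gamma K|$ when $2\le k\le n-2$.
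\item The equality cases were determined for projections of convex sets. It would be interesting to find them for all convex densities, and to extract a stability estimate from the remainder in \eqref{key}.
\item Products of projection volumes along a random flag should be accessible to the same method, provided that Proposition \ref{mono} has an analogue for flags.
\end{itemize}

\end{document}
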